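# Kinematic formulas for compact sets of finite total absolute curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that every $C^2$-diffeomorphic image of a compact set has finite total absolute curvature, in a cohomological sense. We prove that the set has a normal cycle, that such sets are closed under generic intersections, and that they satisfy all kinematic formulas of Riemannian isotropic spaces. This extends the theorem of Fu, Pokorný and Rataj on WDC sets. It also proves their conjecture that nested intersections of smooth domains with normal cycles of bounded mass form an integral geometric regularity class.

## 1. Introduction

Throughout, $d\ge2$, and cohomology is sheaf (Čech) cohomology over a fixed field $k$. A *normal cycle* $N(A)$ of a compact set $A\subset\mathbb R^d$ is a compactly supported Legendrian integral $(d-1)$-cycle $T$ in $\mathbb R^d\times S^{d-1}$ such that
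$$e_T(v,t):=\langle T,\nu,-v\rangle(\{v\cdot x\le t\})=\chi(A\cap\{v\cdot x\le t\})\quad\text{for a.e. }(v,t).$$
Here $\nu$ is the projection to $S^{d-1}$. There is at most one such $T$ [Fu2, Theorem 3.2].

Let $(M,G)$ be an isotropic space: $M$ is a connected oriented Riemannian $d$-manifold, and $G$ is a closed group of orientation-preserving isometries acting transitively on the sphere bundle $\pi:SM\to M$. The Haar measure $d\gamma$ is normalized to project to the Riemannian volume, and $G_o$ is the stabilizer of a point.

The expected normal cycle of $A\cap\gamma B$ is
$$\mathcal J(A,B,\gamma)=N(A)\llcorner\pi^{-1}(\gamma B)+\gamma_*N(B)\llcorner\pi^{-1}(A)+\mathcal J_0 .$$
The current $\mathcal J_0$ is swept out by the arcs joining normals of $A$ to normals of $\gamma B$ at the same point. Up to sign, it is the push-forward of the slice at $\gamma$ of a fibre product $N(A)\times N(B)\times_{\mathcal E}\mathbf C$, where $\mathbf C$ is a fixed semialgebraic chain of dimension $1+\dim G_o$ ([Fu1], [FPR, §§4.2–4.3]).

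A class of compact subsets of $\mathbb R^d$ is an *integral geometric regularity class* [FPR, §5.2] if its members have normal cycles, the class and the cycles are preserved by diffeomorphisms, and for members $A,B$ and a.e. $\gamma$ the set $A\cap\gamma B$ is a member with normal cycle $\mathcal J(A,B,\gamma)$.

### Previous results

Kinematic formulas are known for sets of positive reach (Federer [Fe1]), subanalytic sets (Fu [Fu2]) and WDC sets (Fu–Pokorný–Rataj [FPR, Theorem B], building on [PR]). In $\mathbb R^d$, Pokorný [P] extended them to the class $\mathcal U_{\rm WDC}$ of locally finite unions of WDC sets with WDC intersections. These results rest on the generic transversality of the closed supports of the normal cycles.

Let $\mathcal N$ be the class of sets $\bigcap M_n$, where $M_1\supset M_2\supset\cdots$ are compact smooth domains with $\sup_n\mathbf M(N(M_n))<\infty$. Conjecture 5.2 of [FPR] states that $\mathcal N$ is an integral geometric regularity class. Even the existence of normal cycles was left open there. Limits of $N(M_n)$ can give the wrong cycle, because $M_n$ may have topology that disappears in the limit.

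Recently Cohen-Steiner and Commaret [CC] constructed normal cycles for bounded-mass limits of smooth domains, assuming that the convergence is acyclic or in the homotopy distance. They showed that this covers o-minimal definable sets and WDC sets, and that WDC sets lie in $\mathcal N$. Their theorem concerns existence and continuity of the cycle, not intersections, and its hypothesis excludes such disappearing topology.

### New results

For compact $A$ and continuous $f$, put
$$\mu(A,f)=\sup_{t_0<\dots<t_m}\sum_i\dim H^*\big(A\cap\{f\le t_i\},A\cap\{f\le t_{i-1}\}\big),\qquad \tau(A)=\int_{S^{d-1}}\mu(A,v\cdot x)\,dv .$$
This is a total absolute curvature in the spirit of Kuiper [Ku]. For a smooth domain it is the integral of the absolute Gauss–Kronecker curvature of the boundary.

**Definition.** $\mathcal T(\mathbb R^d)$ is the class of compact sets $A$ such that $\tau(\phi A)<\infty$ for every $C^2$ diffeomorphism $\phi$ of $\mathbb R^d$. A compact set $A\subset M$ belongs to $\mathcal T(M)$ if near each point it agrees, in some chart, with a member of $\mathcal T(\mathbb R^d)$.

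The two definitions agree for $M=\mathbb R^d$ (§7).

**Theorem 1.** Every $A\in\mathcal T(\mathbb R^d)$ has a normal cycle. It is locally determined by $A$, and $N(\phi A)=\tilde\phi_*N(A)$ for all $C^2$ diffeomorphisms $\phi$, where $\tilde\phi$ is the induced contact map (with the usual sign if $\phi$ reverses orientation). Thus $N(A)$ is defined for all $A\in\mathcal T(M)$.

**Theorem 2.** Let $(M,G)$ be isotropic and $A,B\in\mathcal T(M)$. For a.e. $\gamma\in G$,
$$A\cap\gamma B\in\mathcal T(M),\qquad N(A\cap\gamma B)=\mathcal J(A,B,\gamma).$$
Let $(\omega_i)$ be a basis of the invariant $(d-1)$-forms on $SM$, and put $\Phi_i(A,f)=\int_{N(A)}\pi^*f\,\omega_i$. For bounded Borel functions $f,g$, and with the same constants $c^l_{ij}$ as for smooth domains,
$$\int_G\Phi_l\big(A\cap\gamma B,f\cdot(g\circ\gamma^{-1})\big)d\gamma=\sum_{i,j}c^l_{ij}\Phi_i(A,f)\Phi_j(B,g)+\Phi_l(B,g)\int_Af+\Phi_l(A,f)\int_Bg .$$

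**Theorem 3.**

1. $\mathcal T(M)$ contains all compact WDC sets. $\mathcal T(\mathbb R^d)$ also contains $\mathcal N$, the compact $\mathcal U_{\rm WDC}$ sets, the compact sets definable in any o-minimal structure, and the limit sets of [CC].
2. $\mathcal N$ is an integral geometric regularity class.
3. For $d\ge3$ there is $A\in\mathcal N$, neither $\mathcal U_{\rm WDC}$ nor definable, such that $\operatorname{spt}N(A)$ meets the antipodal image of $\gamma\operatorname{spt}N(A)$ for a set of $\gamma$ of positive measure.

So Theorem 2 strictly extends the kinematic formulas of [FPR] and [P], and it holds even when generic transversality fails. It applies to mixed pairs, such as a WDC set and a definable set. It also shows that $\mathcal T(\mathbb R^d)$ is the largest $C^2$-invariant integral geometric regularity class consisting of sets of finite total absolute curvature. We do not decide the unrestricted maximality conjectures of [FPR], nor whether $\mathcal T=\mathcal N$.

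The main step (§5) approximates the constant sheaf $k_A$ by constructible complexes of bounded mass. The use of a random grid comes from the Federer–Fleming deformation theorem. The parabolic scale appears in [ELR] and in Young's approximations in Heisenberg groups [Y]. The resolution of the diagonal and the test complexes are modelled on the toric constructions of [FLTZ] and [Z]. Semicontinuity of Morse numbers is used, in the language of barcodes, in [CC].

## 2. Morse numbers

A *sheaf* means an object of the bounded derived category of sheaves of $k$-vector spaces. For a compactly supported sheaf $F$ and a locally closed set $Z$, put
$$\beta(F;Z)=\dim H_c^*(Z;F),\qquad \mu(F,f)=\sup_{t_0<\dots<t_m}\sum_i\beta(F;t_{i-1}<f\le t_i).$$
We write $A$ in place of $k_A$, which agrees with §1. Betti numbers of compact pairs are Borel functions of the pair, being iterated limits of ranks computed on dyadic cubical neighbourhoods. This gives the measurability needed below.

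If $Z'$ is closed in $Z$, each of $\beta(F;Z)$, $\beta(F;Z')$, $\beta(F;Z\setminus Z')$ is at most the sum of the other two. If closed pairs $(K_n,L_n)$ decrease to $(K,L)$, then $H_c^*(K\setminus L;F)=\varinjlim H_c^*(K_n\setminus L_n;F)$. Hence
$$\beta(F;K\setminus L)\le\liminf\beta(F;K_n\setminus L_n).\tag{2.1}$$

It follows that the $t_i$ in the definition of $\mu$ may be restricted to any dense set. Also, $\mu(F,f)$ is lower semicontinuous under uniform convergence of $f$: pass to a subsequence and subtract constants to make the convergence increasing. By Fatou's lemma, $\tau(\phi A)$ is lower semicontinuous in $\phi$.

Summing along arithmetic progressions gives
$$\int_{\mathbb R}\beta(F;t<f\le t+\delta)\,dt\le\delta\,\mu(F,f).\tag{2.2}$$

**Lemma 2.1.** If $f\le g\le f+\delta$, then
$$\int_{\mathbb R}\beta(F;f\le t<g)\,dt\le\delta\big(\mu(F,f)+\mu(F,g)\big).$$

*Proof.* We have $\{f\le t-\delta\}\subset\{g\le t\}\subset\{f\le t\}\subset\{g\le t+\delta\}$. The integrand is the sum of the dimensions of the kernel and cokernel of $H^*(f\le t;F)\to H^*(g\le t;F)$.

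The kernel lies in the kernel of restriction to $\{f\le t-\delta\}$, so its dimension is at most $\beta(F;t-\delta<f\le t)$. The cokernel is a quotient of the cokernel of restriction from $\{g\le t+\delta\}$, so its dimension is at most $\beta(F;t<g\le t+\delta)$. Apply (2.2). ∎

## 3. Constructible sheaves

Isotropic spaces are real analytic, and "constructible" means $\mathbb R$-constructible. We use the following standard facts.

**(S1)** A sheaf is weakly constructible if and only if its microsupport $SS(F)$ lies in a closed conic subanalytic isotropic set. In that case $SS(F)$ is a subanalytic Lagrangian set [KS, 8.4.2]. At its generic points, $F$ has a microlocal type, which is a complex of vector spaces defined up to shift [KS, §7.5]. The total dimension $m_F\in\{1,2,\dots,\infty\}$ of the type is locally constant. At a generic zero covector it is the dimension of the stalk. We put $m_F=0$ off $SS(F)$.

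**(S2)** (Morse inequality [KS, 5.4.19, 5.4.20, 7.5.3].) Let $F$ be weakly constructible with compact support, and let $f$ be smooth. Suppose that over $\{s<f\le t\}$ the graph of $df$ meets $SS(F)$ only at finitely many generic points, transversally. Then $\beta(F;s<f\le t)$ is at most the sum of $m_F$ over these points.

**(S3)** We have $SS(F\boxtimes F')\subset SS(F)\times SS(F')$. If $F,F'$ are constructible for transverse Whitney stratifications, then $SS(F\otimes F')\subset SS(F)+SS(F')$, and $m_{F\otimes F'}(\xi+\eta)=m_F(\xi)m_{F'}(\eta)$ for generic $\xi,\eta$ [KS, 5.4.1, 5.4.14, 7.5.10, 7.5.13].

**(S4)** Let $*$ denote convolution on $\mathbb R^d$, and let $B_R$ be the closed ball of radius $R$ about $0$. Convolution with $k_{B_R}$ is inverse to convolution with $k_{\operatorname{int}B_R}[d]$ [KS2]. Off the zero section, these operations move microsupports by $(x,\xi)\mapsto(x\mp R\xi/|\xi|,\xi)$ and preserve multiplicities [KS, 7.5.11].

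**(S5)** For constructible $F$ with compact support, the stalkwise Euler characteristic $\chi_F$ is an integer combination of indicators of compact subanalytic sets. Define $N(F)$ by linearity, and define $\mathcal J(F,F',\gamma)$ using $\chi_F,\chi_{F'}$ in place of indicators. Up to the antipodal map, $N(F)$ is the spherical part of the characteristic cycle, whose multiplicities are Euler characteristics of types. It is covariant under analytic diffeomorphisms, and $\pi_*N(F)=\partial[\chi_F]$. Moreover,
$$e_{N(F)}(v,t)=\chi\big(H^*(v\cdot x\le t;F)\big),\qquad N(F\otimes\gamma_*F')=\mathcal J(F,F',\gamma)$$
for a.e. $(v,t)$ and a.e. $\gamma$, respectively ([Fu2], [KS, §§9.4, 9.5, 9.7]).

Let $\Lambda_F$ be the set of unit covectors in $SS(F)$, and put
$$|F|=\int_{\Lambda_F}m_F\,d\mathcal H^{d-1},\qquad\|F\|=|F|+\int\dim H^*(F_x)\,dx .$$
Then $\mathbf M(N(F))\le|F|$ and $\mathcal H^{d-1}(\Lambda_F)\le|F|$.

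**Lemma 3.1.** Let $F$ be weakly constructible on $\mathbb R^d$, supported in a closed ball $D$, with $|F|<\infty$. With constants depending on $D$:

(a) For an analytic diffeomorphism $\phi$, we have $\int_{S^{d-1}}\mu(F,v\cdot\phi)\,dv\le C_\phi|F|$. The constant depends only on bounds for $d\phi$, $d^2\phi$ and $(d\phi)^{-1}$ on $D$.

(b) For $r\le\operatorname{diam}D$, we have $\int\beta(F;0<|x-z|\le r)\,dz\le Cr|F|$.

(c) $F$ is constructible, and $\|F\|\le C|F|$.

*Proof.* For (a), apply Sard's theorem, (S2) and the area formula to the map $\Lambda_F\to S^{d-1}$ sending $(x,\xi)$ to the direction of $(d\phi_x^T)^{-1}\xi$. For (b), do the same with the functions $|x-z|^2/2$ and the map $(x,\xi,\rho)\mapsto x-\rho\xi$ on $\Lambda_F\times(0,r]$.

By (a), $\beta(F;\mathbb R^d)\le C|F|$. Since
$$\dim H^*(F_z)\le\beta(F;\mathbb R^d)+\beta(F;\mathbb R^d\setminus\{z\}),$$
part (b) gives $\|F\|\le C|F|$. It also follows that small closed balls of rational radius about a.e. point have finite-dimensional cohomology.

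For any $x$, restriction from a sufficiently small ball about $x$ to the stalk is an isomorphism [KS, 8.4.7]. It factors through one of the balls just described. So all stalks are finite-dimensional. ∎

**Lemma 3.2.** Let $F,F'$ be constructible on $M$, with supports in a fixed compact set.

(a) $\int_G\|F\otimes\gamma_*F'\|\,d\gamma\le C\|F\|\|F'\|$.

(b) For $0<s\le s_0(M)$, we have $\beta(F\boxtimes F';0<\operatorname{dist}(x,\gamma y)\le s)=0$ outside a set of $\gamma$ of measure at most $Cs|F||F'|$.

*Proof.* (a) For a.e. $\gamma$ the stratifications are transverse, so (S3) applies. The stalk term, and the contributions of covectors $\xi+\gamma\eta$ with $\xi=0$ or $\eta=0$, are bounded by Fubini's theorem.

The other unit covectors $\zeta$ lie on arcs from $\xi\in\Lambda_F$ to $\gamma\eta$, with $\eta\in\Lambda_{F'}$. The quadruples $(\xi,\eta,\gamma,\zeta)$ form the restriction to $\Lambda_F\times\Lambda_{F'}$ of a fixed bundle with fibre $\mathbf C$. This set has dimension $d-1+\dim G$, and its volume weighted by $m_F(\xi)m_{F'}(\eta)$ is at most $C|F||F'|$. Apply the coarea inequality to its projection to $G$. Non-generic pairs $(\xi,\eta)$ form a set of lower dimension and contribute nothing for a.e. $\gamma$.

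(b) By (S2) and (S3), the number vanishes unless $\xi=g_\rho(-\gamma\eta)$ for some $(\xi,\eta,\rho)\in\Lambda_F\times\Lambda_{F'}\times(0,s]$, where $g_\rho$ is the geodesic flow. By isotropy, the solutions $\gamma$ of this equation form a smooth bundle over $SM\times SM\times[0,s_0]$ with compact fibres of dimension $\dim G-2d+1$. Its restriction to $\Lambda_F\times\Lambda_{F'}\times(0,s]$ has dimension $\dim G$ and volume at most $Cs|F||F'|$. Project this set to $G$. ∎

## 4. Approximations

Call a sheaf $W$ on $\mathbb R^m$ *$r$-small* if the natural morphism $W*k_{B_r}\to W*k_{\{0\}}=W$ is zero. This is the notion of torsion behind the convolution distance of [KS2], going back to Tamarkin.

Smallness is preserved by convolution and external product with any sheaf. An extension $W$ of an $r''$-small sheaf by an $r'$-small sheaf $W'$ is $(r'+r'')$-small. Indeed, $W*k_{B_{r''}}\to W$ lifts to $W'$, and by naturality the lift is killed by a further convolution with $k_{B_{r'}}$.

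Write $K^r=K+B_r$. If $W$ is $r$-small with compact support and $L\subset K$ are closed, then
$$H^*(K^r,L^r;W)\to H^*(K,L;W)\quad\text{is zero.}\tag{4.1}$$
To see this, note that $H^*(K;W*k_{B_r})$ is the cohomology of $\{(y,u):|u|\le r,\ y+u\in K\}$ with coefficients pulled back from $W$. The inclusion $K\subset K^r$ factors through this set by $y\mapsto(y,0)\mapsto y$, and likewise for $L$.

**Definition.** An *approximation* of a compact set $A$ is a sequence of morphisms $F_n\to k_A$ such that the $F_n$ are constructible, all supports lie in one closed ball $D$, and the cones are $r_n$-small with $\sum r_n<\infty$. It is *bounded* if $\sup|F_n|<\infty$.

External products of approximations of $A$ and $B$ form an approximation of $A\times B$.

**Lemma 4.1.** Let $(F_n)$ be an approximation of $A$.

(a) For closed $L\subset K$, we have $\beta(A;K\setminus L)\le\liminf\beta(F_n;K\setminus L)$. Hence $\mu(A,f)\le\liminf\mu(F_n,f)$.

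(b) Let $K_p\subset D$ be closed sets indexed by a measure space. Suppose that for each small $r$ there are closed sets $K_{p,r}\supset K_p^r\cap D$ such that, for every $n$,
$$\beta(F_n;K_{p,r}\setminus K_p)=0$$
outside a set of $p$ of measure at most $Cr$, with $C$ independent of $n$ and $r$. Then for a.e. $p$, the map $H^*(K_p;F_n)\to H^*(K_p\cap A)$ is an isomorphism for all large $n$.

*Proof.* Let $W_n$ be the cones.

(a) A finite-dimensional subspace of $H^*(K,L;k_A)$ lifts to $H^*(K^r,L^r;k_A)$ for some $r>0$. By (4.1), it maps to zero in $H^*(K,L;W_n)$ once $r_n\le r$. So it comes from $H^*(K,L;F_n)$.

(b) By (a) and Fatou's lemma, $\beta(A;K_{p,r}\setminus K_p)=0$ outside a set of measure at most $Cr$. Hence $H^*(K_{p,r_n};W_n)\to H^*(K_p;W_n)$ is an isomorphism outside a set of measure at most $2Cr_n$. This map is zero by (4.1), so for such $p$ we have $H^*(K_p;W_n)=0$. Apply the Borel–Cantelli lemma. ∎

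## 5. The deformation theorem

**Theorem 5.1.** A compact set $A\subset\mathbb R^d$ belongs to $\mathcal T(\mathbb R^d)$ if and only if it has a bounded approximation.

Given a bounded approximation, Lemmas 3.1(a) and 4.1(a) yield
$$\tau(\phi A)\le C_\phi\sup|F_n|\tag{5.1}$$
for analytic $\phi$. By Whitney's approximation theorem and lower semicontinuity, this holds for all $C^2$ diffeomorphisms. So $A\in\mathcal T(\mathbb R^d)$.

For the converse, it suffices to treat sets with the following uniform property.

**(U)** The numbers $\tau(\phi A)$ are bounded as $\phi$ ranges over the maps sufficiently $C^2$-close to the identity on some fixed ball around $A$.

Indeed, maps close to the identity agree near $A$ with global diffeomorphisms. So if $A\in\mathcal T(\mathbb R^d)$, the function $\phi\mapsto\tau(\phi A)$ is finite and lower semicontinuous on an open subset of a Banach space. By Baire's theorem it is bounded near some $\phi_0$, and $\phi_0A$ satisfies (U). Once we know that $\phi_0A$ has a bounded approximation, (5.1) for this set and the maps $\phi\circ\phi_0^{-1}$ shows that $A$ itself satisfies (U).

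Assume (U) from now on. By mollification and lower semicontinuity, the bound also holds for maps $C^{1,1}$-close to the identity. Let $\varepsilon=2^{-n}$ be small, and put $\delta=\varepsilon^2$.

### Step 1. An estimate for caps

Let $C_0$ be a dimensional constant, fixed in Step 4. Given a unit vector $e$, write $y=(y',t)\in e^\perp\times\mathbb R$. A *cap* is a set
$$Z=\{0<t\le h(y')\},$$
where $h$ is concave and $C_0\varepsilon$-Lipschitz, $h\le\delta$, and $h(y')\le0$ for $|y'|\ge C_0\varepsilon$.

**Lemma 5.2.** There are $R\ge1$, a compact neighbourhood $\Omega$ of the identity in $GL(d)$, and $C<\infty$ such that the sheaves $E_L=k_{LA}*k_{B_R}$ satisfy
$$\int_\Omega\int_{\mathbb R^d}\beta(E_L;Z+z)\,dz\,dL\le C\varepsilon^{d+1}$$
for all small $\varepsilon$ and all caps $Z$. Here $dL$ is Haar measure.

*Proof.* Write $Z=K_1\setminus K_2$, where $K_1=\{t\le h\}$ and $K_2=\{t\le\min(h,0)\}$ are convex. For closed convex $K$, the Vietoris–Begle theorem gives $H^*(K;E_L)\cong H^*(LA\cap K^R)$, naturally in $K$. Thus
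$$\beta(E_L;Z+z)=\beta(LA;\mathcal L+z),\qquad\mathcal L=K_1^R\setminus K_2^R .$$

We have $K_i^R=\{t\le u_i(y')\}$, where
$$u_1(y')=\max_{|a|\le R}\Big(h(y'-a)+\sqrt{R^2-|a|^2}\Big),$$
and similarly for $u_2$. Maximizers satisfy $|a|\le C_0\varepsilon R$. Each $u_i$ is concave and $C_0\varepsilon$-Lipschitz. Its graph is touched from below at every point by a sphere of radius $R$, so $|D^2u_i|\le2/R$ for small $\varepsilon$. Moreover $0\le u_1-u_2\le\delta$, and $u_1=u_2$ for $|y'|\ge\rho:=C_0(R+1)\varepsilon$.

Fix a smooth cutoff $\kappa$ equal to $1$ on the unit ball and supported in the ball of radius $2$. Let $w_1$ and $w_1-w_2$ be the $5\rho\mathbb Z^{d-1}$-periodizations of $\kappa(y'/\rho)(u_1-u_1(0))$ and $u_1-u_2$, respectively. Then
$$|D^2w_i|\le C(d)/R,\qquad|w_i|+|\nabla w_i|\le C(d,R)\varepsilon,\qquad0\le w_1-w_2\le\delta .$$
The set $\{w_2<t\le w_1\}$ is a periodic union of separated translates of $\mathcal L$.

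Put $\psi_{i,a}(y',t)=(y',t-w_i(y'-a))$. Apply Lemma 2.1 to the functions $e\cdot\psi_{1,a}$ and $e\cdot\psi_{2,a}$, and integrate $a$ over a period cube $P$. For every compact set $A'$ we obtain
$$\int_{\mathbb R^d}\beta(A';\mathcal L+z)\,dz\le\delta\sum_{i=1}^2\int_P\mu(A',e\cdot\psi_{i,a})\,da .\tag{5.2}$$

Take $A'=S_pLA$, where $S_p(y',t)=(y',t+p\cdot y')$. Then
$$\mu(A',e\cdot\psi_{i,a})=\mu\big(\psi_{i,a}LA,\ (p,1)\cdot y\big).$$
The integral of this over $|p|\le1$ is at most $C\tau(\psi_{i,a}LA)$. By (U), the latter is uniformly bounded if $R$ is large, $L$ lies in a small neighbourhood $\Omega'$ of the identity, and $\varepsilon$ is small.

Choose $\Omega$ and $p_0\in(0,1)$, independently of $e$, so that $\Omega\subset S_p\Omega'$ for $|p|\le p_0$. Integrate (5.2) over $|p|\le p_0$ and $L\in\Omega'$, and use the invariance of $dL$. The resulting bound is $C\delta\rho^{d-1}\le C\varepsilon^{d+1}$. ∎

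### Step 2. A fan

Triangulate $\partial[-1,1]^d$ by the standard (Kuhn) triangulation with vertices in $\varepsilon\mathbb Z^d$. We regard a simplex $\sigma$ as its set of vertices, and allow $\sigma=\emptyset$. The cones over the simplices form a complete simplicial fan.

There are $O(\varepsilon^{1-d})$ simplices, and each vertex lies in boundedly many. Vertices $b,b'$ of a common simplex satisfy $|b-b'|\le\sqrt d\,\varepsilon$ and $b\cdot b'\ge1$.

Given numbers $c_b\in[0,\delta]$ and a maximal simplex $\sigma'$, define $a_{\sigma'}\in\mathbb R^d$ by $a_{\sigma'}\cdot b=c_b$ for $b\in\sigma'$. Consecutive vertices of $\sigma'$ differ by $\varepsilon$ times distinct coordinate vectors, and the remaining coordinate is $\pm1$. Therefore $|a_{\sigma'}|\le C_1\varepsilon$, with $C_1=C_1(d)$.

**Lemma 5.3.** Fix $\sigma$ and $y$, and suppose $c_b=b\cdot y$ for $b\in\sigma$. Consider the simplicial cochain complex spanned by those $\sigma'\supset\sigma$ whose vertices all satisfy $b\cdot y\le c_b$. It is acyclic if $|y|>|a_{\sigma'}|$ for every maximal $\sigma'\supset\sigma$.

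*Proof.* The hypothesis excludes that $\sigma$ is maximal. The cones containing $\sigma$ give a complete simplicial fan in $\mathbb R^d/\operatorname{span}\sigma$. Let $\ell$ be linear on each of its cones, with value $b\cdot y-c_b$ at the image of $b$.

On the cone corresponding to a maximal $\sigma'$, the function $\ell$ is given by $y-a_{\sigma'}$. Its derivative in the direction of the image of $y$ is $(y-a_{\sigma'})\cdot y>0$. Hence $\{\ell\le0\}\setminus\{0\}$ is homeomorphic to a closed half-space minus a boundary point, and is contractible.

Shrink to zero the coefficients of the generators at which $\ell>0$. This deformation retracts the set onto the punctured cone over the full subcomplex of the link of $\sigma$ on the vertices with $\ell\le0$. The complex in the statement is a shift of the augmented cochain complex of that subcomplex. ∎

### Step 3. Discretizing the diagonal

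For each vertex $b$ choose $\theta_b\in[0,\delta)$. Let $q_b(s)$ be the smallest element of $\theta_b+\delta\mathbb Z$ strictly greater than $s$. Define closed sets $Y_\sigma\subset X_\sigma\subset\mathbb R^d\times\mathbb R^d$ by
$$X_\sigma=\{(x,y):b\cdot y\le q_b(b\cdot x)\ \ \forall b\in\sigma\},\qquad Y_\sigma=\{(x,y):b\cdot y\le b\cdot x\ \ \forall b\in\sigma\}.$$

Let $\mathcal K$ be the complex with $\bigoplus_{|\sigma|=j}k_{X_\sigma}$ in degree $j-d$, whose differential is restriction with the simplicial signs. Define $\mathcal K_0$ in the same way from the $Y_\sigma$.

Apply Lemma 5.3 with $\sigma=\emptyset$ to the vector $y-x$. It shows that $\mathcal K$ is acyclic where $|x-y|>C_1\varepsilon$, and that $\mathcal K_0$ is acyclic off the diagonal $\Delta$. On $\Delta$, the complex $\mathcal K_0$ is the constant augmented cochain complex of a $(d-1)$-sphere. Thus $\mathcal K_0\cong k_\Delta$.

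Write $E=E_L$, and put
$$E'=\mathcal K\circ E:=R\,\mathrm{pr}_{1!}(\mathcal K\otimes\mathrm{pr}_2^{-1}E).$$
Its support lies within $C_1\varepsilon$ of that of $E$. The restriction $\mathcal K\to\mathcal K_0$ gives a morphism $E'\to E$.

**Lemma 5.4.** The cone of $E'\to E$ is $d^{3/2}\delta$-small.

*Proof.* The kernel of the surjection $\mathcal K\to\mathcal K_0$ has $d$ nonzero terms. Each is a finite sum of sheaves $W_\sigma=k_{X_\sigma\setminus Y_\sigma}$ with $\sigma\ne\emptyset$. It suffices to show that $W_\sigma\circ E$ is $\sqrt d\,\delta$-small.

Choose $b_0\in\sigma$ and put $u=\delta b_0$, so that $b\cdot u\ge\delta$ for $b\in\sigma$. For fixed $(x,y)$, the set
$$I=\{s:(x+su,y)\in X_\sigma\setminus Y_\sigma\}$$
is an interval $[s_1,s_2)$ of length at most $1$.

The convolution $W_\sigma*k_{[-u,0]}$ in the variable $x$ has stalk $H_c^*(I\cap[0,1])$. This is concentrated in degree $0$, and it vanishes if $0\in I$. So $W_\sigma*k_{[-u,0]}\to W_\sigma$ is a morphism of ordinary sheaves that vanishes on all stalks, and it is zero.

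Convolution in $x$ commutes with $\circ E$, and $k_{B_{|u|}}\to k_{\{0\}}$ factors through $k_{[-u,0]}$. The claim follows. ∎

### Step 4. The multiplicities of $E'$

For a simplex $\sigma'$, partition $y$-space into the cells
$$Q=\{l_b<b\cdot y\le l_b+\delta\ \ \forall b\in\sigma'\},\qquad l_b\in\theta_b+\delta\mathbb Z .$$
Over $Q$, the set $X_{\sigma'}$ is $O_Q\times Q$, where $O_Q=\{x:b\cdot x\ge l_b\ \forall b\in\sigma'\}$. Only finitely many cells meet the support of $E$. Ordering them by $\sum l_b$ exhibits $k_{X_{\sigma'}}\circ E$ as a finite iterated extension of the sheaves
$$R\Gamma_c(Q;E)\otimes k_{O_Q}.\tag{5.3}$$
At $x$, the microsupport of (5.3) lies in the cone spanned by those $b\in\sigma'$ with $b\cdot x=l_b$. Therefore
$$SS(E')\subset\bigcup_\sigma\Pi_\sigma\times\operatorname{cone}\sigma,\qquad\Pi_\sigma=\{x:b\cdot x\in\theta_b+\delta\mathbb Z\ \ \forall b\in\sigma\}.$$
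In particular, $E'$ is weakly constructible.

Fix $\sigma\ne\emptyset$ and $\xi$ in the relative interior of $\operatorname{cone}\sigma$. Fix $x_0\in\Pi_\sigma$ such that $b\cdot x_0\notin\theta_b+\delta\mathbb Z$ for all vertices $b$ of the link of $\sigma$; almost every point of $\Pi_\sigma$ has this property. For those $b$ put $c_b=q_b(b\cdot x_0)-b\cdot x_0$. For $\sigma'\supset\sigma$, let
$$Z_{\sigma'}=\{y:0<b\cdot y\le\delta\ \ \forall b\in\sigma,\quad b\cdot y\le c_b\ \ \forall b\in\sigma'\setminus\sigma\}.$$
Let $\mathcal P$ be the complex formed by the $k_{Z_{\sigma'}}$, with the same degrees and signs as $\mathcal K$, and let $\mathcal P_{x_0}$ be its translate by $x_0$. We claim that
$$m_{E'}(x_0,\xi)=\dim H_c^*(\mathbb R^d;\mathcal P_{x_0}\otimes E).\tag{5.4}$$

A term (5.3) can have $(x_0,\xi)$ in its microsupport only if $\sigma'\supset\sigma$ and $l_b=b\cdot x_0$ for all $b\in\sigma$. So the type at $(x_0,\xi)$ is unchanged if we first replace $\mathcal K$ by its subcomplex with terms $\sigma'\supset\sigma$, and then restrict the $y$-integration to
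$$Y=\{y:b\cdot(y-x_0)>0\ \ \forall b\in\sigma\}.$$
For $x$ near $x_0$ and $y\in Y$, the set $X_{\sigma'}$ coincides with $O\times(x_0+Z_{\sigma'})$, where $O=\{x:b\cdot(x-x_0)\ge0\ \forall b\in\sigma\}$. Near $x_0$, the modified sheaf is therefore $k_O\otimes R\Gamma_c(\mathcal P_{x_0}\otimes E)$. Since $k_O$ has multiplicity one at $(x_0,\xi)$, this proves (5.4).

We now bound (5.4) by caps. Choose $b_0\in\sigma$, and use the coordinates $(y',t)$ of $e=b_0/|b_0|$. By Lemma 5.3, $\mathcal P$ is acyclic outside $\{|y|\le C_1\varepsilon,\ t\le\delta\}$. This set lies in the closed convex set
$$\Theta=\{t\le(C_1+1)\delta-\varepsilon|y'|\}.$$
Hence $\mathcal P\cong\mathcal P\otimes k_\Theta$, and (5.4) is at most $\sum_{\sigma'\supset\sigma}\beta(E;x_0+(Z_{\sigma'}\cap\Theta))$.

Remove the strict inequalities $b\cdot y>0$ for $b\in\sigma\setminus\{b_0\}$ one at a time, using
$$\beta(E;Z\setminus H)\le\beta(E;Z)+\beta(E;Z\cap H)$$
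for closed half-spaces $H$. Up to translation by $x_0$, each resulting set is the intersection of $\{0<b_0\cdot y\le\delta\}\cap\Theta$ with closed lower half-spaces of slope at most $d\varepsilon$. It is a cap, with $C_0=\max(d,C_1+1)$. Thus
$$m_{E'}(x_0,\xi)\le M_\sigma(L,x_0,c):=\sum_Z\beta(E_L;x_0+Z),\tag{5.5}$$
where $Z$ runs over boundedly many caps depending only on $\sigma$ and $c=(c_b)$.

### Step 5. Averaging

Choose the $\theta_b$ independently and uniformly, and let $|\sigma|=j\ge1$. The spherical part of $\operatorname{cone}\sigma$ has measure at most $C\varepsilon^{j-1}$. The Jacobian of $x\mapsto(b\cdot x)_{b\in\sigma}$ is also at most $C\varepsilon^{j-1}$.

The numbers $c_b$ in (5.5) do not depend on the offsets of the vertices of $\sigma$. For fixed $x_0$, they are independent and uniform in $[0,\delta]$. Average first over the offsets of $\sigma$ by the coarea formula, and then over the other offsets and $L\in\Omega$. By Lemma 5.2, the mean contribution of $\sigma$ to $|E'|$ is at most
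$$C\varepsilon^{j-1}\cdot\varepsilon^{j-1}\delta^{-j}\,\sup_c\int_\Omega\int_{\mathbb R^d}M_\sigma(L,x,c)\,dx\,dL\le C\varepsilon^{-2}\varepsilon^{d+1}=C\varepsilon^{d-1}.$$
There are $O(\varepsilon^{1-d})$ simplices. So for some $L$ and $\theta$ we have $|E'|\le C$, with $C$ independent of $\varepsilon$.

Finally, put
$$F_n=(L^{-1})_*\big(E'*k_{\operatorname{int}B_R}[d]\big).$$
By (S4) and Lemma 5.4, there is a morphism $F_n\to k_A$ with $C4^{-n}$-small cone. The $F_n$ are weakly constructible, their supports lie in a fixed ball, and $|F_n|\le C$. They are constructible by Lemma 3.1(c). This proves Theorem 5.1. ∎

## 6. Existence and covariance of the normal cycle

The following compactness argument goes back to Fu; see also [CC].

**Lemma 6.1.** Let $T_n$ be Legendrian integral cycles with uniformly bounded masses and supports. If $e_{T_n}(v,t)\to\chi(A\cap\{v\cdot x\le t\})$ almost everywhere, then $N(A)$ exists and $T_n\to N(A)$ in the flat norm.

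*Proof.* By the Federer–Fleming compactness theorem, every subsequence has a further subsequence converging to a Legendrian integral cycle $T$. We may assume that the slices by $\nu$ converge in the flat norm for a.e. $v$ [Fe2, §4.3]. For such $v$, we have $e_{T_n}(v,\cdot)\to e_T(v,\cdot)$ in $L^1_{\rm loc}$. So $T$ is a normal cycle of $A$. Uniqueness finishes the proof. ∎

Let $(F_n)$ be a bounded approximation of $A\in\mathcal T(\mathbb R^d)$, and let $\phi$ be an analytic diffeomorphism. By (2.2) and Lemma 3.1(a), Lemma 4.1(b) applies to the sets $D\cap\{v\cdot\phi\le t\}$, thickened to $D\cap\{v\cdot\phi\le t+Cr\}$. Lemma 6.1 and (S5) then give $N(\phi_*F_n)\to N(\phi A)$. Thus $N(A)$ exists and is covariant under analytic diffeomorphisms.

For a $C^2$ diffeomorphism $\phi$, take analytic diffeomorphisms $\phi_j\to\phi$ locally in $C^2$. The numbers $\tau(\phi_jA)$ are bounded by (5.1). If $|f-g|\le\eta$ on $A$, two applications of Lemma 2.1 give
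$$\int\big|\chi(A\cap\{f\le t\})-\chi(A\cap\{g\le t\})\big|\,dt\le4\eta\big(\mu(A,f)+\mu(A,g)\big).$$
So Lemma 6.1 yields $N(\phi_jA)\to N(\phi A)$ along a subsequence. Since $\tilde\phi_j\to\tilde\phi$ locally in $C^1$, covariance holds for $\phi$.

By Lemma 3.1(b), Lemma 4.1(b) also applies to points, thickened to balls. Thus $\chi_{F_n}\to1_A$ almost everywhere. These functions are bounded in $BV$ by (S5). Hence
$$N(F_n)\to N(A)\ \text{ in the flat norm},\qquad\chi_{F_n}\to1_A\ \text{ in }L^1.\tag{6.1}$$

## 7. Intersections

**Proposition 7.1.** Let $U,V\subset M$ be identified with $\mathbb R^d$ by oriented analytic charts. Let $A\subset U$ and $B\subset V$ belong to $\mathcal T(\mathbb R^d)$ in these charts. For a.e. $\gamma$, the set $A\cap\gamma B\subset U$ belongs to $\mathcal T(\mathbb R^d)$ and has normal cycle $\mathcal J(A,B,\gamma)$.

*Proof.* Take bounded approximations $F_n$ of $A$ and $F_n'$ of $B$, extended by zero to $M$. Put $H_{n,\gamma}=F_n\otimes\gamma_*F_n'$. Only a compact set of $\gamma$ matters. By Lemmas 3.1(c) and 3.2(a),
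$$\int_G\|H_{n,\gamma}\|\,d\gamma\le C.\tag{7.1}$$

*Convergence of cohomology.* Fix an analytic diffeomorphism $\phi$ of $U=\mathbb R^d$. We claim that for a.e. $(\gamma,v,t)$, the natural map
$$H^*(v\cdot\phi\le t;H_{n,\gamma})\to H^*(A\cap\gamma B\cap\{v\cdot\phi\le t\})\tag{7.2}$$
is an isomorphism for all large $n$.

Restrict $t$ to a bounded interval. Inside a closed ball of $U\times V$ containing all supports, consider
$$\begin{aligned}K_0&=\{x=\gamma y,\ v\cdot\phi(x)\le t\},\\ K_1&=\{x=\gamma y,\ v\cdot\phi(x)\le t+s\},\\ K_2&=\{\operatorname{dist}(x,\gamma y)\le s,\ v\cdot\phi(x)\le t+s\}.\end{aligned}$$
For $s=Cr$, the set $K_2$ contains the $r$-neighbourhood of $K_0$ in that ball.

First,
$$\beta(F_n\boxtimes F_n';K_1\setminus K_0)=\beta(H_{n,\gamma};t<v\cdot\phi\le t+s).$$
Its integral over $(\gamma,v,t)$ is at most $Cs$, by (2.2), Lemma 3.1(a) and (7.1).

Next, put $F_{n,v,t}=F_n\otimes k_{\{v\cdot\phi\le t+s\}}$. Apply Lemma 3.2(a) for Euclidean motions to $\phi_*F_n$ and the constant sheaf on a large cube. Keeping only the motions for which the cube agrees with a half-space near the support, we obtain
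$$\iint\|F_{n,v,t}\|\,dv\,dt\le C .$$
Lemma 3.2(b), applied to $F_{n,v,t}$ and $F_n'$, now shows that $\beta(F_n\boxtimes F_n';K_2\setminus K_1)=0$ outside a set of $(\gamma,v,t)$ of measure at most $Cs$.

Thus $\beta(F_n\boxtimes F_n';K_2\setminus K_0)=0$ outside a set of measure at most $Cs$, uniformly in $n$. Lemma 4.1(b), for the approximation $F_n\boxtimes F'_n$ of $A\times B$, proves (7.2).

*Convergence of currents.* Up to sign and Lipschitz push-forward, the three terms of $\mathcal J(F_n,F_n',\gamma)$ are the slices at $\gamma$ of the fibre products
$$N(F_n)\times N(F_n')\times_{\mathcal E}\mathbf C,\qquad N(F_n)\times[\chi_{F_n'}]\times_{\mathcal F}G_o,\qquad[\chi_{F_n}]\times N(F_n')\times_{\mathcal F}G_o$$
of [FPR, §4.3]. Locally these are Cartesian products with fixed integral currents. Their masses and boundary masses are bounded, and by (6.1) they converge in the flat norm to the corresponding currents for $A,B$. Passing to a subsequence, slicing and (S5) give
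$$N(H_{n,\gamma})\to\mathcal J(A,B,\gamma)\quad\text{for a.e. }\gamma.\tag{7.3}$$

*Conclusion.* Choose a countable family of analytic diffeomorphisms that contains the identity and is dense among the $C^2$ diffeomorphisms for local $C^2$ convergence. For a.e. $\gamma$, (7.3) holds, and (7.2) holds for every $\phi$ in this family and a.e. $(v,t)$. By (7.1) and Fatou's lemma, we may also assume that $\|H_{n,\gamma}\|\le C(\gamma)$ along a subsequence depending on $\gamma$.

The five lemma extends (7.2) to relative groups. Since Morse numbers may be computed on a dense set of levels,
$$\mu(A\cap\gamma B,v\cdot\phi)\le\liminf\mu(H_{n,\gamma},v\cdot\phi)\quad\text{for a.e. }v$$
along this subsequence. Lemma 3.1(a) gives $\tau(\phi(A\cap\gamma B))\le C_\phi C(\gamma)$. By lower semicontinuity, this extends to every $C^2$ diffeomorphism. So $A\cap\gamma B\in\mathcal T(\mathbb R^d)$.

Finally, (7.2) and Lemma 6.1 give $N(H_{n,\gamma})\to N(A\cap\gamma B)$ along the same subsequence. Compare with (7.3). ∎

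**End of the proof of Theorem 1.** Suppose that $A,A'\in\mathcal T(\mathbb R^d)$ agree on an open set. For a generically placed closed ball $D$ in this set, Proposition 7.1 shows that $N(A)$ and $N(A')$ both agree with $N(A\cap D)=N(A'\cap D)$ over the interior of $D$. This is locality.

A change of charts agrees near any point with a global diffeomorphism of $\mathbb R^d$. So the definition of $\mathcal T(M)$ is independent of the charts, and by locality and covariance the local cycles glue. ∎

The local and global definitions of $\mathcal T(\mathbb R^d)$ agree. Indeed, the Mayer–Vietoris sequence gives
$$\mu\Big(\bigcup_iA_i,f\Big)\le\sum_{I\ne\emptyset}\mu\Big(\bigcap_{i\in I}A_i,f\Big).\tag{7.4}$$
Apply this to the intersections of $A$ with finitely many small generically placed balls covering it, and use Proposition 7.1 repeatedly.

**Proof of Theorem 2.** Membership in $\mathcal T(M)$, the cycle $N$ and the current $\mathcal J$ are all local. The first assertion therefore follows from Proposition 7.1, applied to finitely many pairs of local representatives of $A$ and $B$.

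The displayed formula, with $\mathcal J(A,B,\gamma)$ in place of $N(A\cap\gamma B)$, is the formal kinematic formula ([Fu1], [FPR, Proposition 4.6]). Its first term comes from fibre integration over $\mathbf C$, and the other two from Fubini's theorem. That computation requires only that $N(A)$ and $N(B)$ be compactly supported integral currents. ∎

## 8. Proof of Theorem 3

**The class $\mathcal N$.** For a compact $C^2$ domain $X$, Morse theory and the area formula for the Gauss map give $\tau(X)\le\mathbf M(N(X))$. If $M_n\downarrow A$, then (2.1) and Fatou's lemma give
$$\tau(\phi A)\le\liminf\tau(\phi M_n)\le C_\phi\sup\mathbf M(N(M_n)).$$
So $\mathcal N\subset\mathcal T(\mathbb R^d)$.

**Definable sets.** A compact definable set is the zero set of a definable $C^2$ function $g\ge0$ [DM]. Inside a large ball, the sets $\{g\le c\}$ are $C^2$ domains for small $c>0$. Their unit normal bundles form a bounded definable family, and so have bounded volume. The preceding argument applies.

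**The limits of [CC].** Both modes of convergence in [CC] are preserved by $C^2$ diffeomorphisms. By [CC, §§3–4], the number of bars in the barcode of a height function is lower semicontinuous under them. The Morse number is at most twice the number of bars. For a smooth domain and a generic height function, the number of bars is at most the number of critical points. Fatou's lemma again gives $\tau(\phi A)<\infty$.

**WDC sets.** This case follows from [CC], but here is a direct proof. The WDC property is $C^2$-invariant, so it suffices to show $\tau(A)<\infty$ for compact WDC sets $A\subset\mathbb R^d$.

Let $f=g-h\ge0$ be an aura for $A=f^{-1}(0)$, with $g,h$ convex. Choose a bounded open set $U\supset A$ and $\eta>0$ such that the Clarke subgradients $\xi$ of $f$ on $U\setminus A$ satisfy $|\xi|\ge4\eta$. Choose $0<c<\min_{\partial U}f$, and put $W=\overline U\cap\{f\le c\}$.

A partition of unity gives a smooth vector field $X$ on $U\setminus A$ with $|X|\le1$ and $\xi\cdot X\le-3\eta$. Its flow, stopped on reaching $A$, deformation retracts $W$ onto $A$. It does not increase $f+v\cdot x$ when $|v|\le\eta$. Hence $\mu(A,v\cdot x)=\mu(W,f+v\cdot x)$ for such $v$.

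Take mollifications $f_j=g_j-h_j$, shifted by constants so that $f_j\uparrow f$ on $\overline U$, and put $W_j=\overline U\cap\{f_j\le c\}$. For large $j$ we have $df_j(X)\le-2\eta$ on $\partial W_j$, so the boundary does not contribute to the Morse theory of $f_j+v\cdot x$. For a.e. $v$ with $|v|\le\eta$, therefore,
$$\mu(W_j,f_j+v\cdot x)\le\#\{x\in U:\nabla f_j(x)=-v\}.$$
By (2.1), Fatou's lemma and the area formula,
$$\int_{|v|\le\eta}\mu(A,v\cdot x)\,dv\le\liminf\int_U|\det D^2f_j|\le\liminf\int_U\det D^2(g_j+h_j)<\infty .$$
Here we used $|\det(P-Q)|\le\det(P+Q)$ for positive semidefinite $P,Q$, and the boundedness of the gradients of the convex functions $g_j+h_j$. Since $\mu(A,v\cdot x)$ depends only on the direction of $v$, we get $\tau(A)<\infty$.

Cutting with small generic balls [FPR, Proposition 4.1] handles WDC sets in manifolds. Together with (7.4), it also handles $\mathcal U_{\rm WDC}$. This proves part 1.

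**Part 2.** The class $\mathcal N$ is stable under diffeomorphisms. By Theorems 1 and 2, it remains to show that $A\cap\gamma B\in\mathcal N$ for $A,B\in\mathcal N$ and a.e. $\gamma$.

Let $M_n\downarrow A$ and $M_n'\downarrow B$ be defining sequences. For a.e. $\gamma$, the boundaries of $M_n$ and $\gamma M_n'$ are transverse for every $n$. The slicing inequality applied to $\mathcal J$ gives
$$\sup_n\int\mathbf M\big(N(M_n\cap\gamma M_n')\big)\,d\gamma<\infty .$$
By Fatou's lemma, for a.e. $\gamma$ these masses are bounded along a subsequence.

Round the corner of $M_n\cap\gamma M_n'$ outwards. Explicitly, pull back a small rescaling of a smooth convex neighbourhood of the negative quadrant by the two defining functions. As the scale tends to zero, the masses of the normal cycles converge to that of the corner domain. We thus obtain smooth domains of bounded mass that contain $M_n\cap\gamma M_n'$ in their interiors and lie within $1/n$ of it. They are neighbourhoods of $A\cap\gamma B$ shrinking to that set, so a subsequence is nested.

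**Part 3.** Let $m=d-1\ge2$, and let $Z\subset\mathbb R^m$ be compact, nowhere dense and of positive measure. Choose disjoint closed balls $D_j$ in a bounded part of $\mathbb R^m\setminus Z$, with centres $z_j$, and vectors $p_j$, such that $(z_j,p_j)$ accumulates at every point of $Z\times\mathbb R^m$.

There are $u_j\in C_c^\infty(\operatorname{int}D_j)$ with
$$u_j(z_j)=0,\qquad\nabla u_j(z_j)=p_j,\qquad\|u_j\|_\infty+\|u_j\|_{W^{2,m}}\le2^{-j}.$$
To construct them, multiply $p_j\cdot(x-z_j)$ by a cutoff in the variable $\lambda^{-1}\log|x-z_j|$. Then $\int|D^2u_j|^m=O(\lambda^{1-m})$ as $\lambda\to\infty$.

Take a large smooth convex body whose flat top face contains $Z$ and all the balls, and replace that face by the graph of $\sum u_j$. Call the result $A$. Placing partial sums on slightly enlarged bodies gives smooth neighbourhoods shrinking to $A$. The unit normal bundle of the graph of a function $u$ has volume at most $C\int(1+|\nabla u|+|D^2u|)^m$, so their normal cycles have bounded mass. Hence $A\in\mathcal N$.

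By locality, $N(A)$ is the classical normal bundle over each bump. Therefore
$$\operatorname{spt}N(A)\supset Z\times S^{d-1}_+,$$
where $S^{d-1}_+$ is the closed upper hemisphere. This set has dimension $2d-2$. Normal cycles of $\mathcal U_{\rm WDC}$ sets have supports of dimension at most $d-1$, by [FPR, Theorem 3.1] and additivity. Also, $A$ is not definable, since the set of non-$C^1$ points of its boundary has positive $(d-1)$-dimensional measure.

By Poincaré's formula, $Z\cap\gamma Z\ne\emptyset$ for a set of motions of positive measure. Any two closed hemispheres meet, so for these motions the two supports contain antipodal normals at a common point. ∎

**Remark.** The definition of normal cycle in [PR] and [P] adds the requirement that almost no half-space touches the support of the cycle. The last example violates it. So Conjecture 5.2 of [FPR] can hold only with Fu's definition, which is the one used here and in [CC].

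## References

[CC] D. Cohen-Steiner, A. Commaret, *Continuity of the normal cycle with respect to $C^0$-topologies*, arXiv:2609.05732.

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[ELR] G. Ewald, D. G. Larman, C. A. Rogers, *The directions of the line segments and of the r-dimensional balls on the boundary of a convex body in Euclidean space*, Mathematika 17 (1970).

[FLTZ] B. Fang, C.-C. M. Liu, D. Treumann, E. Zaslow, *A categorification of Morelli's theorem*, Invent. Math. 186 (2011).

[Fe1] H. Federer, *Curvature measures*, Trans. Amer. Math. Soc. 93 (1959).

[Fe2] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[Fu1] J. H. G. Fu, *Kinematic formulas in integral geometry*, Indiana Univ. Math. J. 39 (1990).

[Fu2] J. H. G. Fu, *Curvature measures of subanalytic sets*, Amer. J. Math. 116 (1994).

[FPR] J. H. G. Fu, D. Pokorný, J. Rataj, *Kinematic formulas for sets defined by differences of convex functions*, Adv. Math. 311 (2017); arXiv:1505.03388.

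[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[KS2] M. Kashiwara, P. Schapira, *Persistent homology and microlocal sheaf theory*, J. Appl. Comput. Topol. 2 (2018); arXiv:1705.00955.

[Ku] N. H. Kuiper, *Morse relations for curvature and tightness*, Lecture Notes in Math. 209, Springer, 1971.

[P] D. Pokorný, *Curvatures for unions of WDC sets*, arXiv:1909.07119.

[PR] D. Pokorný, J. Rataj, *Normal cycles and curvature measures of sets with d.c. boundary*, Adv. Math. 248 (2013).

[Y] R. Young, *Filling inequalities for nilpotent groups through approximations*, Groups Geom. Dyn. 7 (2013).

[Z] P. Zhou, *Twisted polytope sheaves and coherent-constructible correspondence for toric varieties*, arXiv:1701.00689.
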